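\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Quasi-morphisms and volume-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine all homogeneous quasi-morphisms on the identity
component of the group of compactly supported volume-preserving
diffeomorphisms, and on its universal cover, for manifolds of finite
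volume and dimension at least three. Up to homomorphisms, each of them
is the average along trajectories of a quasi-morphism of the
fundamental group. In particular, there are none for balls and
spheres, in contrast with dimension two. No continuity is assumed. The
main tool is a square-root bound for the non-additivity of a
quasi-morphism. It comes from the balancing argument which Entov,
Polterovich and Zapolsky used for the Poisson bracket, and it allows
us to replace diffeomorphisms by discontinuous piecewise affine maps.
\end{abstract}

\section{Introduction and main results}

\subsection{Quasi-morphisms on groups of diffeomorphisms}

For a real function $\mu$ on a group write
$$\partial\mu(f,g)=\mu(fg)-\mu(f)-\mu(g).$$
One calls $\mu$ a {\it homogeneous quasi-morphism} if
\begin{itemize}
\item[(i)] its {\it defect} $D=\sup|\partial\mu|$ is finite;
\item[(ii)] $\mu(g^k)=k\mu(g)$ for all $g$ and all $k\in\Z$.
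\end{itemize}
Such a function is invariant under conjugation and additive on
amenable subgroups, in particular on commuting elements. On a product
of $N$ commutators it is bounded by $2ND$ (see \cite{Bav,Cal}).

Groups of area-preserving diffeomorphisms of surfaces have many
homogeneous quasi-morphisms. They arise from the rotation of tangent
vectors \cite{Rue,BG}, from the braiding of orbits \cite{GG} and from
Floer theory \cite{EP}. Already for the disc and the sphere they form
an infinite-dimensional space.

For volume-preserving diffeomorphisms in dimension $n\geq3$ one
construction is known to survive. It is due to Gambaudo--Ghys
\cite{GG} and Polterovich \cite{Pol}, and it starts from a
quasi-morphism of the fundamental group of the manifold. It has been
extended to bounded cohomology of higher degree by
Brandenbursky--Marcinkowski \cite{BM} and studied further by Nitsche
\cite{Nit}. These works produce examples, and leave the following
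problem: {\it are there any other quasi-morphisms?} To our knowledge
it has been open even for the three-dimensional ball and sphere; see
\cite{Gh} for the dynamical background. If the volume constraint is
dropped, balls and spheres of dimension $n\geq 3$ have no
quasi-morphisms \cite{BIP,Kot,Tsu}. The proofs use arbitrarily many
disjoint copies of a given ball, which a finite invariant volume
forbids.

We show that there are no other quasi-morphisms, on any manifold of
finite volume and dimension $n\geq 3$ (Theorem \ref{thm-main}). The
proof rests on the inequality
$$|\partial\mu(f,g)|\leq 4D\sqrt{\|g\|},$$
where $\|g\|$ is the volume of the region on which $g$ acts
non-trivially (Theorem~\ref{thm-root}).

\subsection{Preliminaries on volume-preserving diffeomorphisms}
\label{subsec-prelim}

Throughout, $M$ is a connected manifold without boundary, compact or
not, of dimension $n\geq3$. It carries a volume form $\omega$ with
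$\int_M\omega=1$, and $\pi=\pi_1(M)$. Isotopies are $C^\infty$-smooth,
compactly supported and start at the identity. Let $\cG=\cG(M)$ be the
group of volume-preserving isotopies up to homotopy with fixed ends,
and let $G=G(M)$ be the group of their time-one maps. The kernel of
$\cG\to G$ is central. For an open set $W\subset M$ we use the same
letter for an element of $\cG(W)$ and for its image in $\cG$.

The {\it flux} homomorphism $\Flux:\cG\to H^{n-1}_c(M;\R)=H_1(M;\R)$
is characterized as follows. Its pairing with a closed $1$-form is the
integral over $x\in M$ of the integral of this form along the
trajectory of $x$. We need two classical results, valid for every
connected manifold of dimension $n\geq3$ with a volume form.

\medskip\noindent{\sc Thurston's theorem} (see \cite[Chapter 5]{Ban}).
{\it The kernel of $\Flux$ is perfect, and its image in $G$ is
simple.} In particular $\ker\Flux=[\cG,\cG]$.

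\medskip\noindent{\sc Moser's theorem} \cite{Mos}. {\it Two volume
forms which define the same orientation and whose difference is
compactly supported with zero integral are related by an isotopy.}
The proof works with parameters, and has the following standard
consequence.
\begin{itemize}
\item[(M)] Suppose that the time-one map of an isotopy preserves
$\omega$ near a compact, possibly empty, set $V$ with connected
complement. Then it can be made volume-preserving by composition with
an isotopy supported off $V$. Moreover, an isotopy with
volume-preserving time-one map is homotopic with fixed ends to a
volume-preserving isotopy.
\end{itemize}

Take an embedded solid torus $(\R/\Z)\times\Delta\subset M$, where
$\Delta\subset\R^{n-1}$ is an open disc and $\omega=d\theta\wedge dx$.
Every embedded loop is the core of arbitrarily thin tori of this kind.
For $\rho\in C_c^\infty(\Delta)$ the isotopy
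$$(\theta,x)\mapsto(\theta+t\rho(x),x),\qquad t\in[0,1],$$
defines an element $s_\rho\in\cG$. We call it a {\it twist} of {\it
strength} $\int\rho$ with support $(\R/\Z)\times\supp\rho$. Note that
$s_{\rho+\rho'}=s_\rho s_{\rho'}$, and that conjugates of twists are
twists.

{\it Twists generate $\cG$.} Indeed, they generate a normal subgroup
$\mathcal N$. By simplicity, each element of $\ker\Flux$ lies in
$\mathcal N$ up to a central factor. By perfectness,
$\ker\Flux\subset\mathcal N$. Finally, a twist of strength $r$ with
core $\ell$ has flux $r[\ell]$, so $\Flux(\mathcal N)=H_1(M;\R)$.

\subsection{The classification}

The complement of the cut locus of a point, for a complete metric on
$M$, is an open cell of full measure. By \cite{GS}, any two positive
volume forms on $\R^n$ with the same finite integral are
diffeomorphic. So we may identify this cell, together with $\omega$,
with the cube $I=(0,1)^n$.

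Let $g\in\cG$, and let $x\in I$ satisfy $gx\in I$. Closing up the
trajectory of $x$ inside $I$ we get an element $\sigma_g(x)\in\pi$.
The function $\sigma_g$ takes finitely many values, since these are
represented by loops of bounded length. With loops composed from right
to left, $\sigma_{fg}(x)=\sigma_f(gx)\sigma_g(x)$. For a homogeneous
quasi-morphism $q$ on $\pi$ put
$$\bar q(g)=\int_M q(\sigma_g(x))\,\omega,\qquad
P_q(g)=\lim_{k\to\infty}\frac{\bar q(g^k)}{k}.$$
This is the construction of \cite{GG,Pol}. The function $P_q$ is a
homogeneous quasi-morphism, and $P_q-\bar q$ is bounded.

Any other measurable system of closing paths, of bounded length over
compact sets, changes $\bar q(g^k)$ by an amount bounded in $k$ and
gives the same $P_q$. Hence the construction is compatible with
restriction to connected open subsets of $M$.

\begin{exam}
If $q$ is a homomorphism, then $P_q=\langle q,\Flux\rangle$. If $s$ is
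a twist of strength $r$ with core $\ell$, then
\begin{equation}\label{eq-twist}
P_q(s)=r\,q(\ell),\qquad \Flux(s)=r[\ell].
\end{equation}
Indeed, under $s_\rho^k$ the point $(\theta,x)$ makes $k\rho(x)+O(1)$
full turns along $\ell$.
\end{exam}

\begin{thm}\label{thm-main}
Every homogeneous quasi-morphism $\mu$ on $\cG$ can be written in a
unique way as
$$\mu=P_q+\lambda\circ\Flux,$$
where $q$ is a homogeneous quasi-morphism on $\pi$ and
$\lambda:H_1(M;\R)\to\R$ is an additive map vanishing on integral
classes.
\end{thm}

The second summand accounts for discontinuous homomorphisms. The
theorem also describes the homogeneous quasi-morphisms on $G$, which
are those on $\cG$ that vanish on loops. If $g$ is a loop, its
trajectories represent a single central element $a\in\pi$, and
$\mu(g)=q(a)$. Thus $\mu$ descends to $G$ exactly when $q$ vanishes on
all such $a$.

\begin{cor}\label{cor-main}
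If $\pi$ is finite, for instance if $M$ is an open ball or a sphere of
dimension $n\geq3$, then every homogeneous quasi-morphism on $\cG$ or
$G$ is zero. More generally, if all homogeneous quasi-morphisms on
$\pi$ are homomorphisms, then the same holds for $\cG$ and $G$, and
the stable commutator length vanishes on their commutator subgroups.
\end{cor}

This follows at once from Theorem \ref{thm-main} and Bavard's duality
\cite{Bav}. It applies to all manifolds with amenable fundamental
group, such as tori.

\subsection{An upper bound for the non-additivity}

An element $g\in\cG$ has a canonical lift to the universal cover of
$M$. We say that $g$ is {\it trivial} on an open set $O\subset M$ if
this lift is the identity over $O$. Let $\|g\|$ be the volume of the
complement of the largest such set. The function $\|\cdot\|$ is
subadditive and invariant under conjugation.

\begin{thm}\label{thm-root}
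For every homogeneous quasi-morphism $\mu$ on $\cG$ with defect $D$
and all $f,g\in\cG$,
$$|\partial\mu(f,g)|\leq4D\sqrt{\|g\|}.$$
\end{thm}

The model for this statement is the theorem of Entov, Polterovich and
Zapolsky \cite{EPZ}, which bounds the non-additivity of a
Hofer-Lipschitz quasi-morphism on two Hamiltonians by the square root
of their Poisson bracket. They compare two long flows. The defect is
paid once, the comparison error is quadratic in time, and the quantity
to be estimated is linear in time by homogeneity. The best choice of
time gives the square root. We apply this argument twice, with volume
in the place of Hofer's norm.

In \cite{EPZ} the non-additivity is continuous in a topology which
ignores derivatives. Here Theorem \ref{thm-root} makes it continuous
in a topology which ignores sets of small volume. So $\partial\mu$
extends to maps which cut $M$ into pieces, where it can be computed.

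Several other ideas are borrowed. Reducing the defect by disjoint
conjugates goes back to \cite{Kot,BIP}. Fragmentation by general
position with respect to skeleta appears in \cite{BIP,Tsu}. The use of
permutations of cubes in dimension $n\geq3$ is in the spirit of
Shnirelman \cite{Shn}.

\bigskip\noindent{\sc Organization of the paper:} In Section
\ref{sec-proofs} we prove Theorem \ref{thm-root}, and deduce Theorem
\ref{thm-main} from two propositions on piecewise affine maps. The
first is proved in Section \ref{sec-pa}. The second is proved,
together with some auxiliary facts, in Section \ref{sec-aux}. Section
\ref{sec-disc} lists remaining questions.

\section{Proofs}\label{sec-proofs}

Fix a homogeneous quasi-morphism $\mu$ on $\cG$ with defect $D$, and
put $c=\partial\mu$. Note that $c(f,g)=c(g,f)$, and that $c$ is
unchanged when an argument is multiplied by a central element.

\subsection{Proof of Theorem \ref{thm-root}}

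We may assume $D>0$.

\medskip\noindent{\sc Step 1: Balancing.} Let $a\geq0$ and $b>0$.
Suppose that for every $T\geq1$ and all conjugates $g_1,\dots,g_T$ of
$g$
$$|\mu(g_1\cdots g_T)-T\mu(g)|\leq a+bT(T-1).$$
We claim that then
\begin{equation}\label{eq-balance}
|c(f,g)|\leq2\sqrt{(a+D)b}\qquad\text{for all }f\in\cG.
\end{equation}
Indeed, $(gf)^T=g_1\cdots g_Tf^T$ with $g_j=f^{j-1}gf^{1-j}$. Apply
$\mu$, use homogeneity and divide by $T$:
$$|c(f,g)|\leq\frac{a+D}{T}+b(T-1).$$
Now take $T=\lceil\sqrt{(a+D)/b}\,\rceil$.

\medskip\noindent{\sc Step 2: Small handlebodies.} By a {\it
handlebody} we mean a compact smooth regular neighborhood of a finite,
possibly disconnected, graph in $M$. We claim that
\begin{equation}\label{eq-handle}
|c(f,g)|\leq2\delta D
\end{equation}
whenever $f,g$ are given by isotopies supported in a handlebody $V$
with $\vol V<\delta$.

We may assume $\delta\leq1$. Put $m=\lfloor1/\delta\rfloor\geq
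1/(2\delta)$. Since $n\geq3$, generic copies of a graph are disjoint.
So there are time-one maps $\phi_1,\dots,\phi_m$ of smooth isotopies
with the sets $\phi_i(V)$ pairwise disjoint. As $m\vol V<1$, there is
a volume form $\omega'$ of total volume $1$ which equals
$(\phi_i)_*\omega$ near each $\phi_i(V)$ and equals $\omega$ outside a
compact set. Moser's theorem gives $\psi$ with $\psi_*\omega'=\omega$.
The map $\psi\phi_i$ preserves $\omega$ near $V$, and $M\setminus V$
is connected. By (M) we get $h_1,\dots,h_m\in\cG$ with the sets
$h_i(V)$ pairwise disjoint.

Isotopies with disjoint supports commute, and therefore
$$c\Big(\prod_ih_ifh_i^{-1},\prod_ih_igh_i^{-1}\Big)=m\,c(f,g).$$
The left side is at most $D$ in absolute value. This proves
\eqref{eq-handle}.

\medskip\noindent{\sc Step 3: Sorting twists.} Let $X\subset M$ be a
compact smooth domain, not necessarily connected. Choose a
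self-indexing Morse function on the cobordism $(X;\emptyset,\partial
X)$. Let $\gamma$ be the union of the ascending manifolds of its
critical points of index at least $2$. This is a compact set, and a
finite union of submanifolds of dimension at most $n-2$.

The descending flow pushes any compact subset of
$\operatorname{int}X\setminus\gamma$ below the level $3/2$. Hence
{\it every compact subset of $\operatorname{int}X\setminus\gamma$ lies
in the interior of a handlebody contained in $X$.} The images of
$\gamma$ under diffeomorphisms compactly supported in
$\operatorname{int}X$ have the same properties. We call them {\it
cuts} of $X$.

\begin{lem}\label{lem-sort}
Let $s_1,\dots,s_N$ be twists supported in $\operatorname{int}X$. Then
$$s_1\cdots s_N=F_1\cdots F_n,$$
where each $F_k$ is a product of $N$ twists supported in the interior
of a handlebody $V_k\subset X$. The sum of the values of $\mu$ on
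these $nN$ twists is $\sum_j\mu(s_j)$.
\end{lem}

\begin{proof}
We prove by induction on $N$ that this holds with the twists in $F_k$
supported in $\operatorname{int}X\setminus\gamma_k$ for some cut
$\gamma_k$. The case $N=0$ is trivial.

Suppose that $F_k$ and $\gamma_k$ are given, and let $s=s_\rho$ be the
next twist. Let $p$ be the projection of its solid torus to $\Delta$.
Put $R_k=F_{k+1}\cdots F_n$, with $R_n=1$, and consider the compact
sets
$$Z_k=p\big(R_k^{-1}(\gamma_k)\cap\supp s\big)\subset\Delta.$$
The points $(R_1y_1,\dots,R_ny_n)$ with $p(y_1)=\dots=p(y_n)$ form a
submanifold of $M^n$ of dimension $2n-1$. On the other hand,
$\gamma_1\times\dots\times\gamma_n$ has codimension at least $2n$. By
general position, after independent small perturbations of the cuts we
have $Z_1\cap\dots\cap Z_n=\emptyset$. If the perturbations are small
enough, the twists in $F_k$ are still supported off $\gamma_k$.

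By a partition of unity write $\rho=\rho_1+\dots+\rho_n$ with
$\supp\rho_k\subset\supp\rho\setminus Z_k$. The twist
$u_k=R_ks_{\rho_k}R_k^{-1}$ is supported in
$\operatorname{int}X\setminus\gamma_k$. Since
$R_k^{-1}F_{k+1}R_{k+1}=1$, we have
$$(F_1u_1)\cdots(F_nu_n)=F_1\cdots F_n\,s_{\rho_1}\cdots s_{\rho_n}
=F_1\cdots F_n\,s.$$
Finally $\sum_k\mu(u_k)=\mu(s)$, because the $s_{\rho_k}$ commute.
\end{proof}

\noindent{\sc Step 4: Thin twists.} Let $s$ be a twist whose support
has volume less than $\eta$. Any $T$ conjugates $s_1,\dots,s_T$ of $s$
are supported in the interior of a compact domain of volume less than
$T\eta$. Apply Lemma \ref{lem-sort}, and then \eqref{eq-handle} inside
each $F_k$:
$$|\mu(s_1\cdots s_T)-T\mu(s)|\leq(n-1)D+2n\eta D\,T(T-1).$$
By \eqref{eq-balance},
\begin{equation}\label{eq-thin}
|c(f,s)|\leq3nD\sqrt\eta\qquad\text{for all }f\in\cG.
\end{equation}

\noindent{\sc Step 5: Small open sets.} We claim that
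\eqref{eq-handle} holds for all $f,g\in\cG(W)$, where $W$ is any
connected open set with $\vol W<\delta$.

Write $f$ and $g$ as products of twists of $W$. Choose a compact
domain $X\subset W$ containing their supports in its interior, and a
cut $\gamma$ of $X$. For each of these twists $s_\rho$, the compact
set $Z=p(\gamma\cap\supp s_\rho)$ has measure zero in $\Delta$, since
$\dim\gamma\leq n-2$. Take a cut-off function $\chi$ equal to $1$ near
$Z$, with support of measure less than $\eta$. Then $s_\rho=s's''$,
where $s'=s_{(1-\chi)\rho}$ is supported in
$\operatorname{int}X\setminus\gamma$ and $s''=s_{\chi\rho}$ satisfies
\eqref{eq-thin}. By conjugation invariance,
$$|\mu(xs_\rho y)-\mu(xs'y)-\mu(s'')|=|c(yxs',s'')|\leq3nD\sqrt\eta$$
for all $x,y\in\cG$.

Replace the twists $s_\rho$ by $s'$ one at a time, and denote the
resulting products by $f',g'$. The terms $\mu(s'')$ cancel in
$c(f,g)-c(f',g')$. The number of twists does not depend on $\eta$, so
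this difference tends to $0$ with $\eta$. But $f'$ and $g'$ are
supported in a common handlebody inside $X$. Hence
$|c(f',g')|\leq2\delta D$, and the claim follows.

\medskip\noindent{\sc Step 6: Conclusion.} Let $B$ be a union of $m$
disjoint closed smooth balls, and suppose that the connected set
$W=M\setminus B$ has volume less than $\delta$. Let $H\subset\cG$ be
the group of elements which are trivial near $B$. Let $H_0$ be its
normal subgroup of elements with time-one map in $G(W)$. Up to central
factors these come from $\cG(W)$, so the defect of $\mu|_{H_0}$ is at
most $2\delta D$.

We claim that $h^2\in H_0$ for every $h\in H$. Choose a union $B^+$ of
slightly larger balls near which $h$ is trivial. Then $h$ defines a
loop in the space of orientation-preserving embeddings $B^+\to M$.
This space is homotopy equivalent to the space of $m$ positive frames
at distinct points. Since $n\geq3$, its fundamental group is the
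$m$-th power of that of the bundle of positive frames. The
trajectories of the centers are contractible in $M$, so our loop comes
from $\pi_1(SO(n))^m=(\Z/2)^m$, and its square is contractible. By
isotopy extension with parameters, the time-one map of $h^2$ is
isotopic to the identity relative to $B^+$. By (M), applied in $W$, it
lies in $G(W)$. This proves the claim.

Thus $H/H_0$ is abelian. Restriction to a normal subgroup with
amenable quotient is isometric in bounded cohomology
\cite[\S8.6]{Mon}. Also, the norm of the bounded class of a
homogeneous quasi-morphism lies between half its defect and its defect
\cite[Chapter 2]{Cal}. Hence the defect of $\mu|_H$ is at most
$4\delta D$.

Now let $\eta>\|g\|$, and let $g_1,\dots,g_T$ be conjugates of $g$.
They are all trivial on an open set whose complement has volume less
than $T\eta$. By Vitali's covering theorem this open set contains a
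union of balls $B$ as above with $\delta=T\eta$. Therefore
$$|\mu(g_1\cdots g_T)-T\mu(g)|\leq4\eta D\,T(T-1).$$
By \eqref{eq-balance}, $|c(f,g)|\leq4D\sqrt\eta$. Let $\eta$ decrease
to $\|g\|$. \qed

\subsection{Proof of Theorem \ref{thm-main}: free fundamental groups}
\label{subsec-free}

Let $\Gamma$ be the following group. An element $\phi$ is a bijection
of $I$, up to null sets, together with a function
$\sigma_\phi:I\to\pi$. We require that $I$ can be divided into
finitely many rational polytopes, on each of which $\sigma_\phi$ is
constant and $\phi(x)=Ax+v$ with $A\in\SL_n(\Q)$ and $v\in\Q^n$. The
product is composition, with
$\sigma_{\phi\psi}(x)=\sigma_\phi(\psi x)\sigma_\psi(x)$. The measure
of the set where $(\phi,\sigma_\phi)\neq(\psi,\sigma_\psi)$ is a
bi-invariant metric on $\Gamma$.

We say that $f\in\cG$ is {\it $\delta$-close} to $\phi\in\Gamma$ if
$(f,\sigma_f)=(\phi,\sigma_\phi)$ almost everywhere on an open set of
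volume greater than $1-\delta$. This relation is preserved by
inversion, and the errors add under multiplication.

Given $\phi$ and $\delta>0$, such an $f$ exists. Indeed, choose
finitely many disjoint closed balls of total volume greater than
$1-\delta$ in the interiors of the pieces of $\phi$. Move their
centers to their images along collision-free paths in the classes
prescribed by $\sigma_\phi$. By the description of the space of
embeddings in Step 6, this motion extends to an isotopy whose time-one
map equals $\phi$ near the balls. Then apply (M).

Theorem \ref{thm-root} now allows us to transfer $c$ to $\Gamma$. We
have
\begin{align*}
c(fu,g)-c(f,g)&=c(gf,u)-c(f,u),\\
c(f,gu)-c(f,g)&=c(fg,u)-c(g,u),
\end{align*}
and both differences are at most $8D\sqrt{\|u\|}$ in absolute value.
If $f$ is $\delta$-close and $f'$ is $\delta'$-close to $\phi$, then
$\|f^{-1}f'\|\leq\delta+\delta'$. So there is a unique function $c$ on
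$\Gamma\times\Gamma$ such that
\begin{equation}\label{eq-extend}
|c(f,g)-c(\phi,\psi)|\leq16D\sqrt\delta
\end{equation}
whenever $f,g$ are $\delta$-close to $\phi,\psi$. It is a uniformly
continuous $2$-cocycle, bounded by $D$.

A bounded $2$-cocycle is called {\it homogeneous} if it vanishes on
all pairs $(x^i,x^j)$ with $i,j\in\Z$. The next two statements are
proved in Sections \ref{sec-pa} and \ref{subsec-straight}.

\begin{prop}\label{prop-cocycle}
There are a homogeneous cocycle $\kappa$ on $\pi$ with
$|\kappa|\leq4D$ and a bounded function $b$ on $\Gamma$ such that
$$c(\phi,\psi)=\int_I\kappa\big(\sigma_\phi(\psi x),\sigma_\psi(x)\big)\,dx
+\partial b(\phi,\psi).$$
\end{prop}

\begin{prop}\label{prop-straight}
There is a number $N_0$, depending only on $n$, with the following
property. Let $w$ be a group word in $r$ letters, let
$a=(a_1,\dots,a_r)\in\cG^r$ and let $\delta>0$. Then there is
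$a'\in\cG^r$ such that each $a_i'$ is $\delta$-close to an element of
$\Gamma$, and $w(a')w(a)^{-1}$ is a product of $N_0$ commutators.
\end{prop}

Assume now that $\pi$ is free, possibly trivial. Then $H^2(\pi;\R)=0$,
so $\kappa=\partial q$ for a function $q$ on $\pi$. This $q$ is a
homogeneous quasi-morphism with defect at most $4D$. We shall show
that $\nu=\mu-P_q$ is a homomorphism.

Put $\nu_0=\mu-\bar q$, so that $\nu-\nu_0$ is bounded. We have
$\partial\bar q(f,g)=\int\kappa(\sigma_f(gx),\sigma_g(x))\,dx$. Thus
\eqref{eq-extend} and Proposition \ref{prop-cocycle} give
\begin{equation}\label{eq-nu}
|\partial\nu_0(f,g)-\partial b(\phi,\psi)|\leq16D(\sqrt\delta+\delta)
\end{equation}
whenever $f,g$ are $\delta$-close to $\phi,\psi$. Note that
$\nu_0(f^{-1})=-\nu_0(f)$. By \eqref{eq-nu} it follows that $b(1)=0$
and $b(\phi^{-1})=-b(\phi)$.

Take any element of $[\cG,\cG]$ and write it as
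$w(a)=[a_1,a_2]\cdots[a_{2N-1},a_{2N}]$. Choose $a'$ by Proposition
\ref{prop-straight}, with $a_i'$ being $\delta$-close to
$\alpha_i\in\Gamma$. Each initial subword of $w(a')$ is
$4N\delta$-close to the corresponding subword of $w(\alpha)$. Expand
$\nu_0(w(a'))$ and $b(w(\alpha))$ letter by letter. The values on
single letters cancel in pairs, and the remaining terms are compared
by \eqref{eq-nu}. So for $\delta$ small in terms of $N$ and $D$,
$$|\nu_0(w(a'))-b(w(\alpha))|\leq1.$$
Denoting by $D'$ the defect of $\nu$, we obtain
$$|\nu(w(a))|\leq(2N_0+1)D'+\sup|\nu-\nu_0|+\sup|b|+1.$$
This bound does not depend on $N$ or $a$. By homogeneity, $\nu$
vanishes on $[\cG,\cG]$. Since $(fg)^T\in f^Tg^T[\cG,\cG]$, we get
$T|\partial\nu(f,g)|\leq2D'$ for all $T$. So $\nu$ is a homomorphism,
and by Thurston's theorem it factors through $\Flux$.

We have shown: {\it if $\pi$ is free, then
$\mu=P_q+\lambda\circ\Flux$, where $\lambda$ is additive and the
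defect of $q$ is at most $4D$.}

\subsection{Proof of Theorem \ref{thm-main}: the general case}

Call a connected open set $V\subset M$ {\it free} if $\pi_1(V)$ is
free. Apply Section \ref{subsec-free} to $(V,\omega/\vol V)$ and
rescale back to $\omega$. We get
\begin{equation}\label{eq-local}
\mu=P_{q_V}+\lambda_V\circ\Flux\quad\text{on }\cG(V),
\end{equation}
where $q_V$ has defect at most $4D/\vol V$. Add the homomorphism
$q_0(\ell)=\lambda_V([\ell])$ to $q_V$, and subtract $\langle
q_0,\cdot\rangle$ from $\lambda_V$. Then \eqref{eq-local} still holds,
and $\lambda_V$ vanishes on integral classes.

For a loop $\ell$ in $V$ and $r\in\R$ put
$$v(\ell,r)=r\,q_V(\ell)+\lambda_V(r[\ell]).$$
By \eqref{eq-twist}, this is the value of $\mu$ on any twist of
strength $r$ in a thin solid torus around an embedded loop close to
$\ell$. Hence it does not depend on the free set $V$ containing
$\ell$. It is also unchanged by small perturbations of $\ell$.

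Fix a smooth triangulation of $M$. The image of a piecewise linear
loop is a finite graph, so it lies in a free set. Two freely homotopic
piecewise linear loops are joined by a continuous family of such
loops. Therefore $v(\ell,r)$ depends only on $r$ and on the free
homotopy class of $\ell$ in $M$. For $a\in\pi$ define
$$q(a)=v(a,1),\qquad\lambda(a,r)=v(a,r)-r\,q(a).$$
On each free $V$ these functions pull back to $q_V$ and to
$\lambda_V(r[\,\cdot\,])$.

Any two elements of $\pi$ come from one free set of volume greater
than $1/2$, namely a large ball with two handles. So $q$ is a
homogeneous quasi-morphism with defect at most $8D$, and $\lambda$ is
additive in each variable. Thus $\lambda$ defines an additive map on
$H_1(M;\Z)\otimes\R=H_1(M;\R)$, which vanishes on integral classes.

By \eqref{eq-local}, the homogeneous quasi-morphism
$\mu'=\mu-P_q-\lambda\circ\Flux$ vanishes on $\cG(V)$ for every free
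$V$. An isotopy supported in the interior of a handlebody is a
commuting product of isotopies supported in free sets, so $\mu'$
vanishes on it too. Since twists generate $\cG$, Lemma \ref{lem-sort}
shows that every element of $\cG$ is a product of $n$ such isotopies.
Hence $\mu'$ is bounded, and so $\mu'=0$.

Finally, in any decomposition as in the theorem, $q(\ell)$ is the
value of $\mu$ on a twist of strength $1$ with core $\ell$. This
determines $q$, and then $\lambda$. \qed

\section{Piecewise affine maps and bounded cocycles}\label{sec-pa}

Here we prove Proposition \ref{prop-cocycle}. We use the facts on
homogeneous cocycles collected in Lemma \ref{lem-hom} below.

Put $L=\pi\times\SL_n(\Q)$. To $\phi\in\Gamma$ we attach two step
functions $I\to L$:
$$J_\phi(x)=(\sigma_\phi(x),d_x\phi),\qquad
\Phi_\phi(y)=J_\phi(\phi^{-1}y).$$
The chain rule gives
\begin{equation}\label{eq-chain}
\Phi_{\phi\psi}(y)=\Phi_\phi(y)\,\Phi_\psi(\phi^{-1}y).
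\end{equation}
By the {\it law} of a function on $I$ we mean the image of Lebesgue
measure under it.

\medskip\noindent{\sc Step 1: Averaging.} Let $S\subset\Gamma$ consist
of the elements with $\sigma=1$ which, for some $k$, permute the cubes
of the grid of mesh $1/k$ by translations. This group is locally
finite, hence amenable.

If $J_\phi=1$ off a set of measure at most $\eps$, then $\phi$ is
within $2\eps$ of $S$. Indeed, on a sufficiently fine and divisible
grid, $\phi$ translates cubes of total volume at least $1-2\eps$ onto
grid cubes, with $\sigma_\phi=1$ on them. This partial map extends to
a permutation.

Write $c$ as the left-invariant cocycle
$\hat c(\phi_0,\phi_1,\phi_2)=c(\phi_0^{-1}\phi_1,\phi_1^{-1}\phi_2)$.
Take a left-invariant mean $\mathfrak m$ on $S$ and put
$$\tau(\phi_0,\phi_1,\phi_2)=
\mathfrak m_{t_0}\mathfrak m_{t_1}\mathfrak m_{t_2}\,
\hat c(\phi_0t_0,\phi_1t_1,\phi_2t_2).$$
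Iterated averaging is a $\Gamma$-equivariant chain map of the standard
resolution $\ell^\infty(\Gamma^{*+1})$ which fixes constants. So it
induces the identity on bounded cohomology (see
\cite[Chapter 4]{Fri}). Thus $\tau$ is a left-invariant cocycle,
$|\tau|\leq D$, and
\begin{equation}\label{eq-avg}
c(\phi,\psi)=\tau(1,\phi,\phi\psi)+\partial b_0(\phi,\psi)
\end{equation}
with $b_0$ bounded. Moreover $\tau$ is right $S$-invariant in each
variable. It is uniformly continuous, because $\hat c$ is and the
metric is bi-invariant.

\medskip\noindent{\sc Step 2: Only the law matters.} Write
$\Phi_i=\Phi_{\phi_i}$. We claim that $\tau(\phi_0,\phi_1,\phi_2)$
depends only on the law of
$$(\Phi_0^{-1}\Phi_1,\ \Phi_1^{-1}\Phi_2):I\to L^2,$$
where inverses and products are taken pointwise in $L$.

By \eqref{eq-chain} this law is invariant under left multiplication of
the triple. So it suffices to compare triples $(1,\phi_1,\phi_2)$ and
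$(1,\phi_1',\phi_2')$ for which $(\Phi_1,\Phi_2)$ and
$(\Phi_1',\Phi_2')$ have the same law. Let $\eps>0$. Approximating the
level sets by unions of grid cubes, we find $t\in S$ such that
$\Phi_{t\phi_i}=\Phi_i\circ t^{-1}$ equals $\Phi_i'$ off a set of
measure $\eps$, for $i=1,2$. Then $(t\phi_i)^{-1}\phi_i'$ has $J=1$
off a set of measure $\eps$. Hence $\phi_i'$ is within $2\eps$ of
$t\phi_it_i$ for some $t_i\in S$. By the invariance properties of
$\tau$,
$$\tau(1,t\phi_1t_1,t\phi_2t_2)=\tau(t,t\phi_1,t\phi_2)
=\tau(1,\phi_1,\phi_2).$$
The claim follows by letting $\eps\to0$. We write $\tau[\xi]$ for the
value of $\tau$ on triples with law $\xi$.

\medskip\noindent{\sc Step 3: Linearity in the law.} Divide $I$ into
$m$ equal parallel slabs. Every function $I\to L$ which is constant on
each slab has the form $\Phi_\phi$. Indeed, an elementary matrix acts
on a slab as a shear, followed by reduction of the changed coordinate
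modulo the side of the slab. Elementary matrices generate
$\SL_n(\Q)$, and $\sigma_\phi$ can be chosen freely.

Consequently the formula
$$\tau_m(x,y)=\tau\Big[\frac1m\sum_{i=1}^m\delta_{(x_i,y_i)}\Big],
\qquad x,y\in L^m,$$
makes sense. It defines a cocycle on the group $L^m$: apply the
cocycle identity for $\tau$ to four elements whose functions $\Phi$
equal $1$, $x_i$, $x_iy_i$ and $x_iy_iz_i$ on the $i$-th slab. By
Lemma \ref{lem-hom}(a),
$$\tau_m=\kappa_m+\partial\beta_m,\qquad|\beta_m|\leq D,\quad
|\kappa_m|\leq4D,$$
with $\kappa_m$ homogeneous, and this decomposition is unique.

The cocycles $\tau_m$ are invariant under permutations of the factors,
and $\tau_{km}$ restricts to $\tau_m$ under the diagonal embedding
$L^m\to L^{km}$. By uniqueness, the same is true of $\kappa_m$ and
$\beta_m$. This has two consequences. First, $\beta_m(x)$ depends only
on the measure $\frac1m\sum_i\delta_{x_i}$. So the $\beta_m$ define a
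bounded function $\beta$ on finitely supported probability measures on
$L$ with rational weights. Second, by Lemma \ref{lem-hom}(b),
$\kappa_m$ is a sum of $m$ copies of one cocycle on $L$. Restriction
to the diagonal identifies this cocycle:
$$\kappa_m(x,y)=\frac1m\sum_{i=1}^m\kappa_1(x_i,y_i).$$

The law attached to $(1,\phi,\phi\psi)$ is that of $(J_\phi(\psi
x),J_\psi(x))$. It is finitely supported with rational weights, and
the product of its two components is $J_{\phi\psi}(x)$. Hence
$$\tau(1,\phi,\phi\psi)=\int_I\kappa_1\big(J_\phi(\psi x),J_\psi(x)\big)\,dx
+\partial b_1(\phi,\psi),$$
where $b_1(\phi)$ is the value of $\beta$ on the law of $J_\phi$. By
Lemma \ref{lem-hom}(b),(c), the cocycle $\kappa_1$ is pulled back from
a homogeneous cocycle $\kappa$ on $\pi$. In view of \eqref{eq-avg},
the proposition holds with $b=b_0+b_1$. \qed

\section{Auxiliary results on cocycles and commutators}\label{sec-aux}

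\subsection{Homogeneous cocycles}

The following facts are known; homogeneous representatives go back to
Bouarich \cite{Bou}. We include the short proofs.

\begin{lem}\label{lem-hom}
\begin{itemize}
\item[(a)] A bounded real $2$-cocycle $z$ on a group $K$ is uniquely a
sum $\kappa+\partial\beta$ with $\kappa$ homogeneous and $\beta$
bounded. One has $|\beta|\leq\sup|z|$ and $|\kappa|\leq4\sup|z|$.
\item[(b)] A homogeneous cocycle on a finite direct product is the sum
of its restrictions to the factors.
\item[(c)] For $n\geq3$, every homogeneous cocycle on $\SL_n(\Q)$ is
zero.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $E=\R\times K$ be the central extension defined by $z$. The
first coordinate is a function on $E$ with coboundary $z$. Its
homogenization $r$ differs from it by a function on $K$ bounded by
$\sup|z|$. The cocycle $\partial r$ descends to $K$ and is the
required $\kappa$. For uniqueness, if $\partial\beta$ is homogeneous,
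then $\beta$ is additive on cyclic subgroups. If $\beta$ is also
bounded, it vanishes.

(b) Note that $r$ is the identity on the central subgroup $\R$. If
$x,y\in E$ project to commuting elements, then $xyx^{-1}=ty$ with
$t\in\R$. Conjugation invariance of $r$ gives $t=0$. So the preimages
of different factors commute, and (b) follows from the additivity of
$r$ on commuting elements.

(c) Lift each elementary matrix to the element of $E$ on which $r=0$.
Each Steinberg relation takes place in a nilpotent subgroup, and $r$
is additive on the preimage of this subgroup. So the lifts satisfy the
Steinberg relations and define a homomorphism $\mathrm{St}_n(\Q)\to
E$. For $n\geq3$ the kernel of $\mathrm{St}_n(\Q)\to\SL_n(\Q)$ is
generated by the Steinberg symbols, which are commutators of lifts of
diagonal matrices \cite[\S9]{Mil}. By the proof of (b) they map to the
identity. Thus the extension splits. On the resulting copy of
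$\SL_n(\Q)$ the function $r$ vanishes on elementary matrices. Every
matrix is a product of a bounded number of these, so $r$ is bounded on
this copy, and hence zero. Therefore $\kappa=0$.
\end{proof}

\subsection{Commutators near the identity}

Let $\square$ be a closed cube in $\R^n$, and let $2\square$ be the
concentric open cube of twice the size. Let $\mathcal P$ be the group
of volume-preserving isotopies of $\R^n$ supported in $\square$, under
pointwise composition. With the $C^\infty$-topology it is a Polish
group.

\begin{lem}\label{lem-baire}
There are a number $N_1$ and a neighborhood of the identity in
$\mathcal P$ all of whose elements represent products of $N_1$
commutators in $\cG(2\square)$.
\end{lem}

\begin{proof}
Let $\mathcal P_N$ be the set of isotopies which represent a product
of $N$ commutators in $\cG(2\square)$. Membership is witnessed by $2N$
isotopies and a smooth homotopy, all supported in one of countably
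many compact subsets of $2\square$. So $\mathcal P_N$ is a countable
union of projections of closed subsets of Polish spaces. It is
therefore analytic, and has the Baire property.

By Thurston's theorem $\cG(2\square)$ is perfect, so the sets
$\mathcal P_N$ cover $\mathcal P$. Hence one of them is non-meager. By
Pettis' theorem \cite[Theorem 9.9]{Kec}, the set $\mathcal
P_N^{-1}\mathcal P_N\subset\mathcal P_{2N}$ is then a neighborhood of
the identity.
\end{proof}

\subsection{Proof of Proposition \ref{prop-straight}}
\label{subsec-straight}

We first recall how to cut off a map. Let $\square'$ be a smaller cube
concentric with $\square$, with center $0$. Let $e:\square\to\R^n$ be
a volume-preserving embedding which is $C^\infty$-close to the
inclusion. Join the inclusion to the $1$-jet of $e$ at $0$ by a short
path of volume-preserving affine maps. Continue to $e$ by the path
$x\mapsto e(0)+(e(tx)-e(0))/t$.

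The velocity field $Y_t$ of this path is small and divergence-free on
a fixed intermediate cube. Multiply the Poincar\'e primitive of
$i_{Y_t}\omega$ by a fixed cut-off function equal to $1$ near
$\square'$, and take the flow of the corresponding field. We get a
volume-preserving isotopy supported in $\operatorname{int}\square$
whose time-one map equals $e$ on $\square'$. It tends to the constant
isotopy in $C^\infty$ as $e$ tends to the inclusion.

\medskip\noindent{\sc Step 1: Two grids.} We look for $a'$ in the form
$a_i'=a_ih_i$. Let $p_0=1,p_1,\dots,p_l$ be the values at $a$ of the
initial subwords of $w$. Then
\begin{equation}\label{eq-error}
E=w(a')w(a)^{-1}\ \text{ is a product of $l$ elements of the form }\
p_jh_i^{\pm1}p_j^{-1}.
\end{equation}
Choose a compact set $K\subset I$ of volume greater than $1-\delta/3$
which all $a_i$ and $p_j$ map into $I$. Consider a fine grid of mesh
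$\eps$ and a coarse grid of mesh $k\eps$ in $I$, where $k$ and
$1/(k\eps)$ are integers. Call a closed fine cube $C$ {\it good} if it
meets $K$ and each $p_j(C)$ lies in the interior of a coarse cube.

For small $\eps$ and $C$ meeting $K$, the diameter of $p_j(C)$ is at
most $A\eps$, with $A$ independent of $k$ and $\eps$. The
$A\eps$-neighborhood of the coarse walls has volume at most $2nA/k$,
and the $p_j$ preserve volume. So we can fix $k$ such that, for all
small $\eps$, the good cubes have total volume greater than
$1-2\delta/3$. Let $C'\subset C$ be the smaller concentric cube with a
fixed rational ratio and relative volume greater than $1-\delta/3$.

\medskip\noindent{\sc Step 2: Straightening.} Let $C$ be a good cube
with center $x$. Since $\SL_n(\Q)$ is dense in $\SL_n(\R)$, there is a
rational volume-preserving affine map $\alpha_{i,C}$ with
$$|\alpha_{i,C}(x)-a_i(x)|\leq\eps^2,\qquad
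|d\alpha_{i,C}-d_xa_i|\leq\eps.$$
Rescale $C$ to unit size. Then $a_i^{-1}\alpha_{i,C}$ tends to the
inclusion in $C^\infty$ as $\eps\to0$, uniformly in $C$. Cutting it
off, we get an isotopy $h_{i,C}$ supported in $\operatorname{int}C$
with $a_ih_{i,C}=\alpha_{i,C}$ on $C'$. After rescaling, $h_{i,C}$
tends to the constant isotopy uniformly in $C$. Put
$h_i=\prod_Ch_{i,C}$.

The cubes $C'$ have total volume greater than $1-\delta$. On each of
them $a_i'$ is rational affine and $\sigma_{a_i'}$ is constant. The
complements in $I$ of $\bigcup C'$ and of $a_i'(\bigcup C')$ are
rational polyhedra of equal volume. Triangulate them rationally, and
slice the simplices further until all have the same volume. Any two
rational simplices of equal volume are related by a rational affine
map of determinant $1$. Hence the restriction of $a_i'$ to $\bigcup
C'$ extends to an element of $\Gamma$, to which $a_i'$ is
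$\delta$-close.

\medskip\noindent{\sc Step 3: The error.} Each isotopy
$p_jh_{i,C}^{\pm1}p_j^{-1}$, where we conjugate by the time-one map of
$p_j$, is supported inside a coarse cube. By \eqref{eq-error},
$E=\prod_RE_R$ is a commuting product of isotopies supported in the
interiors of coarse cubes $R$. For small $\eps$, the doubles $2R$ of
the cubes which occur lie in $I$.

At scale $\eps$ the maps $p_j$ near $K$, and their inverses, have
derivatives of each positive order bounded independently of $\eps$.
The numbers $k$ and $l$ are fixed. So, after rescaling $R$ to unit
size, $E_R$ tends to the identity in $\mathcal P$ as $\eps\to0$,
uniformly in $R$. By Lemma \ref{lem-baire}, for small $\eps$ each
$E_R$ is a product of $N_1$ commutators in $\cG(2R)$.

Color the coarse cubes with $2^n$ colors so that cubes of one color
have disjoint doubles. A product of commutators with disjoint supports
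is a single commutator. Hence $E$ is a product of $N_0=2^nN_1$
commutators. \qed

\section{Discussion and open problems}\label{sec-disc}

The proof indicates why the two-dimensional constructions have no
analogues for $n\geq3$. Braiding of orbits disappears in Step 6 of the
proof of Theorem \ref{thm-root}, where only a finite group of framings
remains. Rotation of tangent vectors disappears in Lemma
\ref{lem-hom}(c), which fails for $\SL_2(\Q)$ because of the Euler
class. The quasi-morphism of \cite{EP} on the sphere detects the
equator, which cannot be displaced. For $n\geq3$, Step 2 of the same
proof displaces every handlebody of volume less than $1/2$.

Corollary \ref{cor-main} says that the commutator length of $g^k$
grows sublinearly in $k$ when $M$ is a ball or a sphere. Our argument
does not show that it is bounded.

\begin{question}
Let $M$ be a ball or a sphere of dimension $n\geq3$. Is every element
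of $G(M)$ a product of a bounded number of commutators?
\end{question}

Homogeneous quasi-morphisms modulo homomorphisms form the kernel of
the map from the second bounded cohomology to the ordinary one.
Theorem \ref{thm-main} identifies these kernels for $\pi$ and for
$\cG$. The averaging map itself is defined in all degrees
\cite{BM,Nit}.

\begin{question}
Is the averaging map $H^2_b(\pi;\R)\to H^2_b(\cG;\R)$ an isomorphism?
Does the same hold in higher degrees when $n$ is large compared with
the degree?
\end{question}

\end{document}
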